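\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{remark}
\newtheorem*{notat}{Notation}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sz}{sz}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\St}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
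\newcommand{\eps}{\varepsilon}

\begin{document}

\title[On the dimension of complex Weierstrass functions]{On the dimension of images and graphs of complex Weierstrass functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every real $b>1$, every $\alpha\in[1/2,1)$ and arbitrary phases $\theta_n$, the complex Weierstrass function $W(x)=\sum_{n=1}^\infty b^{-\alpha n}e^{2\pi\ii(b^nx+\theta_n)}$ satisfies $\dim_HW(E)=\dim_H(\graph W|_E)=(\dim_HE)/\alpha$ for every set $E\subset\R$. This is a deterministic counterpart of Kaufman's dimension doubling theorem for planar Brownian motion. For $\alpha<1/2$ the image and the graph of $W$ have dimensions $2$ and $3-2\alpha$, and the uniform statement fails. The results follow from an estimate, with the optimal exponent, for the set of times which the curve spends in an arbitrary small disc.
\end{abstract}

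\maketitle

\section{Introduction}

This paper is concerned with the planar curves
\begin{equation}\label{eq:W}
W:\R\to\C,\qquad W(x)=\sum_{n=1}^\infty a_ne^{2\pi\ii b_nx},
\end{equation}
where $0<b_1<b_2<\cdots$ and $a_n\in\C$ satisfy
\begin{equation}\label{eq:ass}
b_{n+1}/b_n\to b\in(1,\infty),\qquad \kappa\,b_n^{-\alpha}\le|a_n|\le b_n^{-\alpha}
\end{equation}
for some $\alpha\in(0,1)$ and $\kappa\in(0,1]$. The basic example is the complex Weierstrass function, with $b_n=b^n$ and $a_n=b^{-\alpha n}e^{2\pi\ii\theta_n}$. Such functions are $\alpha$-H\"older, and their dimensions are expected to be those of a fractional Brownian path of index $\alpha$.

For real graphs this is now known. Rapidly growing frequencies, $b_{n+1}/b_n\to\infty$, were treated by Besicovitch and Ursell \cite{BU} and in general by Bara\'nski \cite{B2}. For $b_n=b^n$, the graph of the classical Weierstrass function was shown to have Hausdorff dimension $2-\alpha$ by Hunt \cite{Hu} for random phases, and by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} and Shen \cite{S} for integer $b$; see also Ren and Shen \cite{RS1}. Arbitrary real bases were settled recently by Iuzhakov (as reported in \cite{L}) and by Liu \cite{L}.

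Much less is known about the curve $W$ itself. It fills an open set for suitable parameters with $\alpha<1/2$, by results of Salem and Zygmund \cite{SZ}, Belov \cite{Be} and Bara\'nski \cite{B1}. For integer $b$ and zero phases, Ren and Shen \cite{RS2} proved that its graph in $\R^3$ has dimension $\min(1/\alpha,3-2\alpha)$. Lai, Lau and Zhang \cite{LLZ} showed that for random phases and a fixed Borel set $E\subset\R$, almost surely
\begin{equation}\label{eq:LLZ}
\begin{aligned}
\dim_HW(E)&=\min\big((\dim_HE)/\alpha,\,2\big),\\
\dim_H(\graph W|_E)&=\min\big((\dim_HE)/\alpha,\,\dim_HE+2-2\alpha\big).
\end{aligned}
\end{equation}
They conjectured the deterministic version for all $b>1$, $\alpha\in(0,1]$ and all Borel sets \cite[Conjecture~6.1]{LLZ}, and remarked that they knew of no result on the dimension of the deterministic image for $\alpha\ge1/2$. A formula valid for all sets simultaneously is called a uniform dimension theorem. The model is Kaufman's theorem \cite{K} that planar Brownian motion almost surely doubles the dimension of every set; see \cite{MP} for fractional Brownian motion.

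We prove that such a theorem holds without any randomness.

\begin{thm}\label{thm:main}
Let $W$ be given by \eqref{eq:W} and \eqref{eq:ass}.
\begin{itemize}
\item[\rm(a)] If $1/2\le\alpha<1$, then for every set $E\subset\R$,
\[
\dim_HW(E)=\dim_H(\graph W|_E)=\frac{\dim_HE}{\alpha}.
\]
\item[\rm(b)] If $\alpha<1/2$ and $\dim_HE=1$, then $\dim_HW(E)=2$ and $\dim_H(\graph W|_E)=3-2\alpha$.
\item[\rm(c)] If $\alpha<1/2$, then there are compact sets $E$ with $\dim_HE\ge1-2\alpha$ and $\dim_HW(E)$ arbitrarily small.
\end{itemize}
\end{thm}

Thus for $\alpha<1$ the formulas \eqref{eq:LLZ} always hold for intervals, and they hold for all sets exactly when $\alpha\ge1/2$. For instance, $\sum2^{-n/2}e^{2\pi\ii2^nx}$ doubles the dimension of every set. Theorem~\ref{thm:main} is deduced from the following estimate.

\begin{thm}\label{thm:cover}
Let either $d=2$ and $f=W+\psi$, or $d=1$ and $f=\re W+\psi$, where $\psi:\R\to\R^d$ is Lipschitz. Put $s_0=\max(0,1-\alpha d)$. For every $\eps>0$ there is $C$ such that for all $0<r\le R\le1$, every interval $I$ of length $R$ and every $y\in\R^d$, the set
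\[
\{x\in I:|f(x)-y|\le r^\alpha\}
\]
can be covered by $C(R/r)^{s_0+\eps}$ intervals of length $r$.
\end{thm}

\begin{rem}
The exponent $s_0$ is optimal, because $f(I)$ is covered by $C(R/r)^{\alpha d}$ balls of radius $r^\alpha$. We do not treat the endpoint $\alpha=1$, nor lacunary frequencies whose ratios have no limit.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:cover}]
We pull back a set of diameter $\delta$, using $r=\delta^{1/\alpha}$, with $R=1$ for the image and $R=\delta$ for the graph. Applied to coverings, this gives
\begin{equation}\label{eq:pull}
\dim_HE\le s_0+\alpha\dim_Hf(E),\qquad \dim_HE\le(1-\alpha)s_0+\alpha\dim_H(\graph f|_E).
\end{equation}
Together with the H\"older bounds \eqref{eq:holder} below, this proves (a) and (b).

For (c), fix a large $K$ and a small $r_0$, and let $r_{n+1}=r_n^K$. By the pigeonhole principle, every interval of length $r_n$ contains $\lceil c(r_n/r_{n+1})^{s_0}\rceil$ disjoint closed intervals of length $r_{n+1}$ which are mapped into one disc of radius $Cr_{n+1}^\alpha$. Iterating, we get a Cantor set $E$ whose image is covered by $r_n^{-s_0}$ discs of radius $Cr_n^{\alpha K}$. Hence $\dim_HW(E)\le s_0/(\alpha K)$. By Theorem~\ref{thm:cover}, an interval of length $r\in[r_{n+1},r_n]$ meets at most $C(r/r_{n+1})^{s_0+\eps}$ intervals of generation $n+1$. The natural measure on $E$ therefore gives it mass at most $C^{n+2}r^{s_0-K\eps}$. Since $n=o(|\log r|)$ and $\eps$ is arbitrary, $\dim_HE\ge s_0$.
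\end{proof}

The case $d=1$ of Theorem~\ref{thm:cover} is a step towards the case $d=2$. It also determines the Assouad dimension of the real graph, which was asked for in \cite[Question~17.11.1]{Fr} and shown in \cite{CG} to be less than $2$ for integer bases.

\begin{cor}
The graph of $\re W$ over $[0,1]$ has Assouad dimension $2-\alpha$.
\end{cor}
\begin{proof}
The lower bound follows from \eqref{eq:pull}. Take a square of side $R\le1$, let $r\le R$ and put $\varrho=\max(r,R^{1/\alpha})$. The part of the graph in the square lies over $C(R/\varrho)^{1-\alpha+\eps}$ intervals of length $\varrho$. Over each of them it is covered by $C(\varrho/r)\min(R,r^\alpha)/r$ squares of side $r$. The product of these numbers is at most $C(R/r)^{2-\alpha+\eps}$.
\end{proof}

The paper is organized as follows. Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:lem} we assume that Theorem~\ref{thm:cover} fails and pass to a series with the largest possible zero set. In Section~\ref{sec:rig} we prove the key fact: if the series looks nearly the same around two typical zeros, then the magnified difference is locally constant on the zero set. This leads to a contradiction for algebraic $b$ in Section~\ref{sec:alg} and for transcendental $b$ in Section~\ref{sec:tr}.

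The passage to an extremal set follows Furstenberg \cite{Fu}. The principle that extremal configurations do not survive small perturbations underlies the projection theorems of Orponen \cite{O} and Wu \cite{Wu}, which use inverse theorems such as Hochman's \cite{Ho}. We use instead a relative entropy identity and a shearing argument of the kind familiar from Ratner's work. The division into algebraic and transcendental bases, and differentiation along a contracting Galois conjugate, appear also in Liu's study \cite{L} of Lebesgue typical points. Lemma~\ref{lem:dioph} adapts classical arguments of Pisot, Gelfond \cite{G}, and Davenport and Schmidt \cite{DS}.

\section{Preliminaries}\label{sec:prelim}

We write $\dim_H$ and $\overline{\dim}_B$ for the Hausdorff and upper box dimension, and refer to \cite{F,Fr} for the definitions. If $f:\R\to\R^d$ is locally $\alpha$-H\"older, then
\begin{equation}\label{eq:holder}
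\dim_Hf(E)\le\dim_H(\graph f|_E)\le\min\big((\dim_HE)/\alpha,\ \dim_HE+d(1-\alpha)\big).
\end{equation}
By Taylor's formula, if a $C^n$ function takes finitely many values on a perfect set, then its derivatives of orders $1,\dots,n$ vanish on this set.

\begin{notat}
We fix $b,\alpha,\kappa$ and $d\in\{1,2\}$. The map $\Pi:\C\to\R^d$ is the real part if $d=1$ and the identity if $d=2$. We put $e(x)=e^{2\pi\ii x}$, and $\omega_k(x)$ is the fractional part of $b^kx$. The letters $c,C$ denote positive constants. \emph{Logarithms and entropies are taken to base $b$.}

For $j\ge0$, let $\DD_j$ be the partition of $\R$ into dyadic intervals of the length which lies in $(b^{-j}/2,b^{-j}]$. The element containing $x$ is $I_j(x)$. For a map $Y:\R\to\R^n$, we denote by $Y^{(m)}$ the partition according to the elements of $\DD_m$ containing the coordinates of $Y$. We write $H$ for the Shannon entropy with respect to a given finitely supported probability measure $\sigma$; see \cite{CT}. If $\sigma(I_j(x))>0$, then $\sigma^{x,j}$ is the image of $\sigma(\,\cdot\mid I_j(x))$ under $z\mapsto b^j(z-x)$. It is a probability measure on $[-1,1]$.
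\end{notat}

The next lemma is a form of Fano's inequality.

\begin{lem}\label{lem:fano}
Let $Y:\R\to\R^n$ and let $\HH$ be a partition refining $Y^{(m)}$. Choose an atom of $\HH$ according to $\sigma$, and then two independent points $x,x'$ according to $\sigma$ conditioned on this atom. Then
\[
H(Y^{(m+K)}\mid\HH)\le\log(2\cdot3^n)+n\log(2b^K)\,\PP\big(|Y(x)-Y(x')|_\infty\ge b^{-m-K}/2\big).
\]
\end{lem}
\begin{proof}
Conditioning on $x'$ does not change the left side. Revealing whether the event on the right occurs costs at most $\log2$. If it does not occur, there are at most $3^n$ possibilities for the atom of $Y^{(m+K)}$ containing $x$. Otherwise there are at most $(2b^K)^n$.
\end{proof}

We also need a version of the classical uniqueness theorem for lacunary series.

\begin{lem}\label{lem:uniq}
Let $(z_k)_{k\in\Z}$ be bounded. If $g(x)=\re\sum_{k\in\Z}b^{-\alpha k}z_k(e(b^kx)-1)$ vanishes on an open interval, then all $z_k$ are zero.
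\end{lem}
\begin{proof}
Put $t_k=b^{-\alpha k}|z_k|$. Take a smooth $\chi$ with integral $1$ and compact support in the interval. Pairing the distribution $g^{(n)}$ with $\chi(x)e(-b^kx)$, we get for $k\ge0$ and $n,r\ge1$
\[
t_kb^{nk}\le C_r\sum_{l\in\Z}t_lb^{nl}b^{-r\max(k,l)},
\]
with $C_r$ independent of $n$ and $k$. The case $n=1$ shows that $t_k$ decays faster than any power of $b^{-k}$. Hence $t_kb^{nk}$ attains its maximum $\mu_n$ over $k\ge0$ at some $k_n$, and the case $r=1$ gives $\mu_n\le C(1+\mu_n)(k_n+1)b^{-k_n}$. If $t_k\ne0$ for infinitely many $k\ge0$, then $\mu_n\to\infty$ and $k_n\to\infty$, which is impossible. So $g$ is analytic, and the absolutely convergent trigonometric series $g'$ vanishes identically.
\end{proof}

\section{Lemmas}\label{sec:lem}

Let $\WW$ be the family of all functions
\[
F(x)=y+\Pi\sum_{k\in\Z}b^{-\alpha k}c_k\big(e(b^kx)-1\big),\qquad y\in\R^d,\quad \kappa\le|c_k|\le1.
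\]
They are uniformly $\alpha$-H\"older, and convergence of $y$ and of every $c_k$ implies locally uniform convergence. The magnification
\[
F^{x,j}(h)=b^{\alpha j}F(x+b^{-j}h)
\]
belongs to $\WW$ and has coefficients $c_{j+k}e(b^{j+k}x)$. We denote by $F_{<j}$ the $C^\infty$ function $F(x)-\Pi\sum_{k\ge j}b^{-\alpha k}c_ke(b^kx)$.

Let $Z(n)$ be the least number such that for every $F\in\WW$ the set $\{x\in[0,1]:|F(x)|\le b^{-\alpha n}\}$ can be covered by $Z(n)$ closed intervals of length $b^{-n}$. By magnification, $Z(n+n')\le Z(n)Z(n')$. Hence the limit
\[
s=\lim_{n\to\infty}\frac{\log Z(n)}n\in[0,1]
\]
exists, and $Z(n)\ge b^{sn}$ for all $n$.

\begin{lem}\label{lem:red}
If $s\le s_0$, then Theorem~{\rm\ref{thm:cover}} holds.
\end{lem}
\begin{proof}
Fix $n$. Compare the function $h\mapsto b_j^\alpha(f(x+h/b_j)-y)$ with the element of $\WW$ which has the same value at $0$ and coefficients $c_k=b_{j+k}^\alpha a_{j+k}e(b_{j+k}x)$ for $k>-j$ (and $c_k=1$ otherwise). We have $b_{j+k}/b_j\to b^k$ and $\inf_ib_{i+1}/b_i>1$. By dominated convergence, the difference tends to $0$ as $j\to\infty$, uniformly in $h\in[0,1]$, $x$ and $y$. So for large $j$, the part of $\{|f-y|\le b_{j+n}^{-\alpha}\}$ in any interval of length $1/b_j$ is covered by $CZ(n)$ intervals of length $1/b_{j+n}$, with an absolute constant $C$. If $n$ is large, then $CZ(n)\le(b_{j+n}/b_j)^{s_0+\eps}$ for large $j$. It remains to iterate.
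\end{proof}

\emph{In the rest of the paper we assume that $s>s_0$ and derive a contradiction.} We do this first for $d=1$ and then for $d=2$, by the same argument. When $d=2$ we may therefore use the inequality $s\le1-\alpha$ for the real family.

\begin{defn}
A pair $(F,L)$ is \emph{critical} if $F\in\WW$ vanishes on the perfect set $L\subset[-1,1]$ and $\overline{\dim}_BL\ge s$.
\end{defn}

\begin{lem}\label{lem:exist}
A critical pair exists.
\end{lem}
\begin{proof}
For every $n$ there are $F_n\in\WW$ and a $b^{-n}/2$-separated subset of $[0,1]$ with at least $b^{sn}$ points, on which $|F_n|\le b^{-\alpha n}$. Let $\sigma_n$ be the uniform measure on this set and put $s_n=s-n^{-1/2}$. Choose $0\le j\le n$ and a point $x$ of the set maximizing $b^{s_nj}\sigma_n(I_j(x))$. The maximum is at least $1/2$ and at most $3b^{(1-s_n)(n-j)-\sqrt n}$, so $n-j\to\infty$. By maximality, $\sigma_n^{x,j}$ gives mass at most $Cr^{s_n}$ to intervals of length $r\in[b^{j-n},1]$. On its support, which contains $0$, we have $|F_n^{x,j}|\le b^{-\alpha(n-j)}$. A subsequential limit gives a function $F\in\WW$ vanishing on the support $L$ of a probability measure with mass at most $Cr^s$ on intervals of length $r$. Since $s>0$, the pair $(F,L)$ is critical.
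\end{proof}

Let $(F,L)$ be any critical pair. We choose a sequence of triples $(M,N,\sigma)$, where $M,N$ are integers and $\sigma$ is a finitely supported probability measure on $L$, such that
\[
M\to\infty,\qquad N\ge M^3,\qquad H(\DD_N)\ge(s-o(1))N.
\]
We can require \emph{either} that $N\le8M^3$, \emph{or} that $M$ runs through a prescribed infinite set. All limits refer to this sequence. Let
\[
j\in\{1,\dots,N\},\qquad m\in\{1,\dots,M\},\qquad x\in L
\]
be independent random variables, with $j,m$ uniform and $x$ of law $\sigma$. Telescoping in $j$ gives, uniformly for $0\le\ell\le CM^2$,
\begin{equation}\label{eq:avg}
\E\,H(\DD_{j+\ell}\mid\DD_j)\ge\frac\ell N\big(H(\DD_N)-H(\DD_\ell)\big)\ge(s-o(1))\ell.
\end{equation}

Put $\phi(y)=e^{-|y|}$ for $y\in\R^d$. Covering $\R^d$ by unit balls and using the definition of $Z$, we obtain
\begin{equation}\label{eq:up}
\int_I\phi(b^{\alpha u}F/2)\le CZ(u-j)\,b^{-u}\qquad\text{for }I\in\DD_j,\ u\ge j.
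\end{equation}

\begin{defn}
A \emph{weight of level $u$}, with constant $C_0$, is a positive continuous function $w$ such that $w\le C_0\,\phi(b^{\alpha u}F)$ on $\R$, and $w\ge1/C_0$ on every element of $\DD_u$ meeting $L$. The basic example is $w_u=\phi(b^{\alpha u}F)$.
\end{defn}

For a weight $w$ of level $u$ we write $w(I)=\int_Iw$ and
\[
\Phi_w(j)=\int\log\big(b^uw(I_j(x))\big)\,d\sigma(x),\qquad \Delta_w(j)=\Phi_w(j)-\Phi_w(j+1)-H(\DD_{j+1}\mid\DD_j).
\]
Let $I=I_j(x)$ and consider the probability vectors $(\sigma(J)/\sigma(I))_J$ and $(w(J)/w(I))_J$, indexed by the intervals $J\in\DD_{j+K}$ contained in $I$. Let $h_K$ be the entropy of the first vector, and let $\tau_K(w)$ be the $\ell^1$ distance between the two. The $\sigma$-average of their relative entropy is $\Delta_w(j)+\dots+\Delta_w(j+K-1)$. Hence $\Delta_w\ge0$, and by Pinsker's inequality
\begin{equation}\label{eq:pinsker}
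\int\tau_K(w)^2\,d\sigma(x)\le C\sum_{i=j}^{j+K-1}\Delta_w(i).
\end{equation}

\begin{lem}\label{lem:weights}
Let $0\le\ell\le2M/\alpha$, and let $w$ be a weight of level $j+\ell$ depending on $j$, with a fixed constant $C_0$. Then, uniformly in $\ell$ and in the choice of weights,
\[
\E\,\Phi_w(j)=s\ell+o(M),\qquad \E\sum_{i=j}^{j+\ell-1}\Delta_w(i)=o(M).
\]
\end{lem}
\begin{proof}
Since $\Phi_w(j+\ell)=O(1)$, we have
\[
\Phi_w(j)=H(\DD_{j+\ell}\mid\DD_j)+\sum_{i=j}^{j+\ell-1}\Delta_w(i)+O(1).
\]
By \eqref{eq:up}, the left side is at most $\log Z(\ell)+O(1)=s\ell+o(M)$. Now use \eqref{eq:avg} and $\Delta_w\ge0$.
\end{proof}

Thus at most scales \emph{every} weight is distributed like $\sigma$. We record three consequences. A continuous function $g:\R\to\R$ will be called \emph{flat, of exponent $\beta$}, if $\beta>\alpha$ and
\[
|g(x+h)|\le C|h|^\beta\big(1+\big|\log|h|\big|\big)\qquad\text{for }x\in L,\ 0<|h|\le1.
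\]

\begin{lem}\label{lem:typ}
Let $I=I_j(x)$ and $u=j+\lceil m/\alpha\rceil$. Fix an integer $K$ with $b^{\alpha K}\ge2$.
\begin{itemize}
\item[\rm(a)] Put $X_K=\log\big(b^Kw_{u+K}(I)/w_u(I)\big)$. For every $\eps>0$,
\[
\limsup\PP\big(\min(h_K,X_K)<(s-\eps)K\big)\le C\,\frac{\log Z(K)-sK+1}{\eps K},
\]
where $C$ depends only on $b,\alpha$. The right side tends to $0$ as $K\to\infty$.
\item[\rm(b)] If $\psi\in C_c(\R^d)$ and $\psi\ge0$, then $\tau_K\big((\phi+\psi)(b^{\alpha u}F)\big)\to0$ in probability.
\item[\rm(c)] Assume that $N\le8M^3$ and that $g$ is flat, of exponent $\beta$. Choose an integer $\ell$ uniformly from $[2m/(\alpha+\beta),m/\alpha]$, put $t=\lfloor\beta\ell\rfloor-m$, and let
\[
w_{n,t}=\phi(b^{\alpha n}F)\,\phi(b^{\beta n-t}g).
\]
Then $\tau_K(w_{j+\ell,t})\to0$ and $w_{j+\ell,t-1}(I)/w_{j+\ell,t}(I)\to1$ in probability.
\end{itemize}
\end{lem}
\begin{proof}
Put $\ell_0=\lceil M/\alpha\rceil$.

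(a) At most $CZ(K)$ elements of $\DD_{j+K}$ meet $L\cap I$, so $h_K\le\log Z(K)+C$. On the other hand, $\E h_K\ge sK-o(1)$ by \eqref{eq:avg}. Markov's inequality for $\log Z(K)+C-h_K$ gives the estimate for $h_K$.

For $J\in\DD_u$ we have $\sup_Jw_u\le Cb^uw_u(J)$ by H\"older continuity. Moreover, $w_{u+K}\le w_u\,\phi(b^{\alpha(u+K)}F/2)$. So \eqref{eq:up} gives $w_{u+K}(J)\le CZ(K)b^{-K}w_u(J)$, and therefore $X_K\le\log Z(K)+C$, for any $u\ge j$. If $u-j$ is uniform on $\{1,\dots,\ell_0\}$, the mean of $X_K$ telescopes in $u$ and equals $sK+o(1)$ by Lemma~\ref{lem:weights}. Restricting $u-j$ to the $M$ distinct values $\lceil m/\alpha\rceil$ multiplies the mean of a non-negative quantity by at most $2/\alpha$. We conclude by Markov's inequality again.

(b) The function $w=(\phi+\psi)(b^{\alpha u}F)$ is a weight of level $u$. By Lemma~\ref{lem:weights}, the sum of $\Delta_w(i)$ over the pairs $(i,u)$ with $1\le u-\ell_0\le N$ and $u-\ell_0\le i<u$ is $o(NM)$. The events $j\le\ell_0$ and $m\le K$ have probability $o(1)$, and every value of $(j,u)$ has probability at most $1/(NM)$. So the claim follows from \eqref{eq:pinsker}.

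(c) It suffices to work on the event $j>\ell_0$, $m\ge\eps M$, for a fixed $\eps>0$. There, for large $M$, we have $\log N+1\le t\le CM$ and $K\le\ell\le\ell_0$, and every value of $(j,\ell,t)$ has probability at most $C_\eps/(NM^2)$. For $n\le2N$ and $t\ge\log N$, flatness shows that $w_{n,t}$ is a weight of level $n$, with a uniform constant. The first claim follows as in (b), after summing also over $t$. For the second, the numbers
\[
\Phi_{w_{j+\ell,t}}(j)-\Phi_{w_{j+\ell,t-1}}(j)=\int\log\frac{w_{j+\ell,t}(I)}{w_{j+\ell,t-1}(I)}\,d\sigma(x)
\]
have non-negative integrands and telescope in $t$. By Lemma~\ref{lem:weights}, their sum over all the triples $(j,\ell,t)$ in the above range is $o(NM^2)$.
\end{proof}

\section{Rigidity of critical pairs}\label{sec:rig}

We keep the setting of the previous section. Let $\mathcal P_j$ be the partition, with $M$ atoms, which records which of the $M$ equal parts of $I_j(x)$ contains $x$. A \emph{coupling} is a random quadruple $(j,m,x,x')$ such that $(j,m,x)$ and $(j,m,x')$ both have the law described above, and $x,x'$ lie in one atom of $\mathcal P_j$. For a function $g$ of exponent $\beta$ we define the magnified difference
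\[
\nabla g(h)=b^{\beta j+m}\big(g(x'+b^{-j}h)-g(x+b^{-j}h)\big).
\]
The function $F$ has exponent $\alpha$, and a part of a series has the same exponent as the whole.

\begin{prop}\label{prop:rig}
Suppose that for every term of the sequence $(M,N,\sigma)$ we are given a coupling and an event of probability at least $p>0$. If $N\le8M^3$, let also a finite list of flat functions be given. Then along a subsequence we can choose outcomes in these events such that $j/M\to\infty$, $m\to\infty$, the coefficients of $F^{x,j}$ converge, so that $F^{x,j}\to\hat F\in\WW$, and $\sigma^{x,j}$ converges weakly to a measure $\hat\sigma$ whose support $\hat L$ has the following properties.
\begin{itemize}
\item[\rm(a)] The pair $(\hat F,\hat L)$ is critical, $0\in\hat L$, and $\diam\hat L$ is bounded below by a positive number depending only on $p,b,\alpha,\kappa,d$.
\item[\rm(b)] If along a further subsequence $\nabla F\to G$ uniformly on $[-1,1]$, then $G(\hat L)$ is finite.
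\item[\rm(c)] If, in addition, $\nabla g$ converges uniformly on $[-1,1]$ for a function $g$ from the list, then the limit vanishes on $\hat L$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that we have countably many bad events, and that the upper limits of their probabilities have sum less than $p$. By a diagonal argument, we can choose the outcomes so that each bad event occurs only finitely often. By Lemma~\ref{lem:typ} we can therefore arrange the following, for both $x$ and $x'$.
\begin{itemize}
\item There are integers $K_1<K_2<\cdots$, with $K_1$ large and depending only on $p,b,\alpha,\kappa,d$, such that for each $i$, eventually $\min(h_{K_i},X_{K_i})\ge s(1-2^{-i})K_i$.
\item The limits in Lemma~\ref{lem:typ}(b),(c) hold for all large $K$, for $\psi=0$ and a countable dense family of non-negative $\psi\in C_c(\R^d)$, and for all $g$ in the list. We use the same $\ell$ for $x$ and $x'$.
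\item We have $j/M\to\infty$ and $m\to\infty$, and for each $K$ the ratio $\sigma(I_{j+K}(x))/\sigma(I_j(x))$ is bounded away from $0$. (It is less than $\eps$ with probability at most $2b^K\eps$.)
\end{itemize}
We pass to subsequences whenever compactness allows. Primes denote objects attached to $x'$.

(a) The third property gives $0\in\hat L$, and clearly $\hat F=0$ on $\hat L$. If $\hat L$ is covered by $n$ intervals of length $b^{-K}$, then $\limsup h_K\le\log(Cn)$. Taking $K=K_i$, we get $\overline{\dim}_B\hat L\ge s$ and $\diam\hat L\ge b^{-K_1}$. If $\hat\sigma$ had an atom of mass $a$, then $\limsup h_K\le(1-a)\log Z(K)+C$, which is false for $K=K_i$ with large $i$. So $\hat\sigma$ has no atoms and $\hat L$ is perfect.

Likewise $\hat\sigma'$ has no atoms. Put $I=I_j(x)$ and $I'=I_j(x')$. By the definition of a coupling, the intervals $b^j(I-x)$ and $b^j(I'-x')$ converge to the same interval. Its interior $U$ has full measure for both $\hat\sigma$ and $\hat\sigma'$.

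(b) Let $u=j+\lceil m/\alpha\rceil$, and let $\mu$ be the image of the measure $dz/w_u(I)$ on $I$ under
\[
z\mapsto(h,y)=\big(b^j(z-x),\ b^{\alpha u}F(z)\big).
\]
Since $\int\phi(y)\,d\mu=1$, we may assume that $\mu$ converges vaguely on $[-1,1]\times\R^d$. Let $\mm$ be the second marginal of the limit. For each $\psi$ in our family, the normalized first marginal of $(\phi+\psi)(y)\,d\mu$ tends to $\hat\sigma$, because all $\tau_K$ tend to $0$. Subtracting the case $\psi=0$, we see that
\[
\mu\to\hat\sigma\times\mm,\qquad\text{and likewise}\qquad\mu'\to\hat\sigma'\times\mm'.
\]
Next, $\int\phi(b^{\alpha K}y)\,d\mu=b^{X_K-K}$, and the region $|y|>K^2b^{-\alpha K}$ contributes at most $e^{-K^2/2}$ to this integral. Taking $K=K_i$, we obtain
\begin{equation}\label{eq:locdim}
\liminf_{r\to0^+}\frac{\log\mm(B(0,r))}{\log r}\le\frac{1-s}\alpha<d.
\end{equation}
In particular $\mm\ne0$, and likewise $\mm'\ne0$.

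We may assume that $b^{\alpha(u-j)-m}\to\theta\in[1,b^\alpha]$. Over the common part of the two magnified intervals, $\mu'$ is a constant multiple of the image of $\mu$ under the shear $(h,y)\mapsto(h,y+b^{\alpha(u-j)-m}\nabla F(h))$. Both limit measures are non-zero over $U$, so these constants converge to some $\lambda\in(0,\infty)$. Hence for every $\psi\in C_c(\R^d)$,
\[
\Big(\int\psi\,d\mm'\Big)\,d\hat\sigma'(h)=\lambda\Big(\int\psi(y+\theta G(h))\,d\mm(y)\Big)\,d\hat\sigma(h).
\]
Compare this identity with the one for a fixed $\psi\ge0$ which is positive on a large ball. It follows that the translate of $\mm$ by $\theta G(h)$ is proportional to $\mm'$ for $\hat\sigma$-almost every $h$, and by continuity for every $h\in\hat L$. Thus $\theta G(\hat L)$ lies in a coset of the closed subgroup
\[
\Gamma=\{a\in\R^d:\text{the translate of $\mm$ by $a$ is proportional to }\mm\}.
\]
It remains to prove that $\Gamma$ is discrete.

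If not, $\Gamma$ contains a line $\R\xi$ with $|\xi|=1$. The factor of proportionality is continuous on $\Gamma$. Translating $B(0,r)$ along the line, we get for small $r$
\[
\mm(B(0,r))\le Cr\,\mm(V_r),\qquad V_r=\{y:|y|<3,\ \dist(y,\R\xi)<r\}.
\]
For $d=1$ this contradicts \eqref{eq:locdim}. For $d=2$, apply the case $d=1$ to the real series $\im(\bar\xi F)$. It shows that in every $J\in\DD_u$, the points $z$ with $b^{\alpha u}F(z)\in V_r$ have total length at most $C_\eps r^{1-\eps}|J|$. If there is such a point, then $|J|\le Cw_u(J)$. Summing over $J\subset I$ and passing to the limit, we obtain $\mm(V_r)\le C_\eps r^{1-\eps}$ for every $\eps>0$. This again contradicts \eqref{eq:locdim}.

(c) Take $\ell,t$ from Lemma~\ref{lem:typ}(c). Let $\nu$ be the probability measure on $b^j(I-x)$ with density proportional to $w_{j+\ell,t}(x+b^{-j}h)$, and define $\nu'$ in the same way. Then $\nu\to\hat\sigma$ and $\nu'\to\hat\sigma'$, so both give mass $1-o(1)$ to the common part of their intervals. There we have $\nu\le C\nu'$, because $\nabla F$ and $\nabla g$ are bounded, $\alpha\ell\le m$ and $0\le\beta\ell-t-m<1$. Moreover,
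\[
\int\phi\big((b-1)b^{\beta(j+\ell)-t}g(x+b^{-j}h)\big)\,d\nu(h)=\frac{w_{j+\ell,t-1}(I)}{w_{j+\ell,t}(I)}\to1.
\]
Hence $b^{\beta j+m}g(x+b^{-j}h)\to0$ in $\nu$-measure. The same holds for $x'$ in $\nu'$-measure, and therefore in $\nu$-measure. So $\nabla g\to0$ in $\nu$-measure. Since $\nu\to\hat\sigma$, the uniform limit of $\nabla g$ vanishes on $\hat L$.
\end{proof}

In the next two sections we construct suitable couplings. For a pair $x,x'$ we define $v_k\in[-1/2,1/2)$ by
\[
v_k\equiv b^k(x'-x)\pmod1,\qquad k\in\Z,
\]
so that $e(b^kx')=e(b^kx)e(v_k)$.

\section{Algebraic bases}\label{sec:alg}

Let $b$ be algebraic, with minimal polynomial $q_0+q_1X+\dots+q_DX^D\in\Z[X]$. Put $B=\sum_i|q_i|/|q_0|$. Let $\St$ be the space of real sequences $(y_k)_{k\ge0}$ which tend to $0$ and satisfy
\begin{equation}\label{eq:rec}
q_0y_k+q_1y_{k+1}+\dots+q_Dy_{k+D}=0.
\end{equation}
The roots of the polynomial are simple. So for every non-zero $y\in\St$ there is $\gamma(y)>0$ such that $\max_{0\le i<D}|y_{k+i}|$ is comparable to $b^{-\gamma(y)k}$.

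Let $(F,L)$ be a critical pair, where $F$ has coefficients $c_k$. We call a bounded complex sequence $p=(p_k)_{k\ge0}$ \emph{null} if the function
\[
F[p](x)=\re\sum_{k\ge0}b^{-\alpha k}p_kc_ke(b^kx)
\]
agrees on $L$ with a $C^\infty$ function. Null sequences form a real vector space containing the constant $1$. Products of sequences are taken termwise.

\begin{lem}\label{lem:null}
For every $n\ge0$ there are a critical pair and non-zero $y^1,\dots,y^n\in\St$ such that $p^S=\prod_{i\in S}(\ii y^i)$ is null for every $S\subset\{1,\dots,n\}$.
\end{lem}

\begin{proof}
The case $n=0$ is Lemma~\ref{lem:exist}. Suppose that the statement holds for $n$, with the pair $(F,L)$. For $S\ne\emptyset$, subtract from $F[p^S]$ a $C^\infty$ function to obtain a function $g_S$ vanishing on $L$. Put $\beta=\alpha+\sum_{i\in S}\gamma(y^i)$ and $r=\lceil\beta\rceil-1$. The $k$-th coefficient of the series is $O(b^{-\beta k})$. Hence $g_S\in C^r$, and $g_S^{(r)}$ has locally the modulus of continuity $C|h|^{\beta-r}(1+|\log|h||)$. Since $L$ is perfect, the derivatives of $g_S$ of order less than $\beta$ vanish on $L$. So $g_S$ is flat, of exponent $\beta$.

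Below, $g$ stands for $F$ or one of the $g_S$, and $\beta$ for its exponent. We write $g_{<j}$ for the function obtained by deleting the terms with $k\ge j$. Choose triples $(M,N,\sigma)$ with $N\le8M^3$. Fix a large integer $A$, and an integer $A'$ exceeding all the numbers $A+\beta$. Let $Y_j(x)$ be the real vector formed by
\[
\omega_j(x),\dots,\omega_{j+D-1}(x)\qquad\text{and}\qquad b^{(\beta-l)j}g_{<j}^{(l)}(x)\quad\text{for all $g$ and }1\le l\le A'.
\]
For $x\in L$, the last quantity is $O(j)$ if $l=\beta$ and $O(1)$ otherwise. For $l\ge\beta$ we see this by summing the terms with $k<j$. For $l<\beta$ we use $g^{(l)}(x)=0$ and sum the terms with $k\ge j$. Consequently $H(Y_j^{(K)})=O(\log N)=o(M)$ for fixed $K$.

\smallskip
\emph{Step 1. If $|Y_j(x)-Y_j(x')|_\infty\le\eta$, then}
\begin{equation}\label{eq:past}
|v_k|\le C\eta\,b^{A(j-k)}\qquad\text{\emph{for all }}k\le j.
\end{equation}
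The sum $\sum_iq_iv_{k+i}$ is always an integer. Let $k_0$ be the largest $k<j$ for which it is non-zero, or $-\infty$ if there is none. Then $|v_k|\le\eta B^{j-k}$ for $k_0<k\le j$. We may assume that $b^{A-2}\ge2B$. It thus suffices to bound $\theta=\eta b^{A(j-k_0)}$ from below when $k_0$ is finite. If $\theta$ is small, then $|v_{k_0}|\ge1/(2|q_0|)$. For $l\in\{A-1,A\}$ consider
\[
\frac{b^{(\alpha-l)k_0}}{(2\pi)^l}\re\big(F_{<j}^{(l)}(x')-F_{<j}^{(l)}(x)\big)=\sum_{k<j}b^{(l-\alpha)(k-k_0)}\re\big(\ii^lc_ke(b^kx)(e(v_k)-1)\big).
\]
The left side, and the sum of the terms with $k>k_0$, are $O(\theta)$. For one of the two values of $l$, the term with $k=k_0$ has modulus at least $\kappa/|q_0|$. If $A$ is large, the terms with $k<k_0$ contribute at most $\kappa/(2|q_0|)$. Hence $\theta\ge c$.

\smallskip
\emph{Step 2. The coupling.} Divide $\R/\Z$ into equal arcs of a fixed length smaller than $1/(2b)$ and $1/\sum_i|q_i|$. Put $N'=N+M^2$. For integers $j\le N$, let $\FF_j$ be the partition which records the arc containing $b^kx$ for $j\le k<N'+D$, and also $\omega_k^{(2M)}$ for $N'\le k<N'+D$.

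If $x,x'$ lie in one atom of $\FF_0$ and $|x-x'|\le1/2$, then by induction $|b^k(x-x')|\le1/(2b)$ for $0\le k\le N$. So $H(\FF_0)\ge H(\DD_N)-C$. Let $\ell=\lfloor M/(2A)\rfloor$. Since $H(\FF_{N-\ell})=O(M^2)=o(N)$, telescoping gives
\[
\E\,H(\FF_{j-\ell}\mid\FF_j)\ge(s-o(1))\ell.
\]
By \eqref{eq:past}, the atom of $\FF_j\vee Y_j^{(M)}$ containing $x$ lies in one atom of $\FF_{j-\ell}$, unless some $b^kx$ with $j-\ell\le k<j$ is within $Cb^{-M/2}$ of an endpoint of an arc. By averaging, we can rotate the arcs, depending on $(M,N,\sigma)$, so that this has probability $O(Mb^{-M/2})$. Then $\E H(\FF_{j-\ell}\mid\FF_j\vee Y_j^{(M)})=o(1)$, and hence $\E H(Y_j^{(M)}\mid\FF_j)\ge cM$.

Put $\HH=\FF_j\vee\mathcal P_j\vee Y_j^{(m)}$. Telescoping in $m$ and using $H(\mathcal P_j\vee Y_j^{(K)})=o(M)$, we get for every fixed $K$
\[
\E\,H(Y_j^{(m+K)}\mid\HH)\ge cK-o(1),
\]
with $c$ independent of $K$. Given $j$ and $m$, choose $x,x'$ as in Lemma~\ref{lem:fano}. This is a coupling. For a sufficiently large fixed $K$, the event
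\begin{equation}\label{eq:far}
b^{-m-K}/2\le|Y_j(x)-Y_j(x')|_\infty\le b^{-m}
\end{equation}
has probability bounded away from $0$. We apply Proposition~\ref{prop:rig} to this event and the list $(g_S)$, and obtain a critical pair $(\hat F,\hat L)$.

\smallskip
\emph{Step 3. The limits.} Along a subsequence, $(b^{\gamma(y^i)j}y^i_{j+k})_{k\ge0}$ converges to a non-zero $\hat y^i\in\St$. Let $\hat p^S$ be the corresponding products. The function $b^{\beta j}g_S(x+b^{-j}h)$ vanishes on the support of $\sigma^{x,j}$, and its part with $k\ge j$ tends to $\hat F[\hat p^S]$. For the remaining part, the derivatives of order greater than $\beta$ are bounded on compact sets, and those of order less than $\beta$ are bounded at $0$. If $\beta$ is an integer, the derivative of order $\beta$ at $0$ is bounded too, since the whole function vanishes at points converging to a non-zero point of $\hat L$. So the remaining part has a $C^\infty$ subsequential limit, and $\hat p^S$ is null for $(\hat F,\hat L)$.

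Since $x,x'$ lie in one atom of $\FF_j$, the numbers $v_k$ satisfy \eqref{eq:rec} for $j\le k<N'$. Hence $v_{j+k}=\sum_\zeta z_\zeta\zeta^k$ for $0\le k<N'-j+D$, where $\zeta$ runs over the conjugates of $b$. The first $D$ and the last $D$ of these values give
\[
|z_\zeta|\le Cb^{-m},\qquad|z_\zeta\zeta^{N'-j}|\le Cb^{-2M}.
\]
So $b^mv_k$ is bounded for $j\le k\le N'$, and the conjugates with $|\zeta|\ge1$ contribute $o(1)$ to it. Along a subsequence, $(2\pi b^mv_{j+k})_{k\ge0}$ tends to some $\hat y^{n+1}\in\St$. The terms with $k>N'$ contribute $O(b^{M-\alpha M^2})$ to $\nabla g$. By dominated convergence, $\nabla(g-g_{<j})$ converges uniformly, and the real part of the limit is $\hat F[\ii\hat y^{n+1}\hat p^S]$, where $S=\emptyset$ if $g=F$.

The derivatives of $\nabla g_{<j}$ at $0$ of orders $1,\dots,A'$ are bounded by \eqref{eq:far}. Its value at $0$ is bounded because $\nabla g(0)=0$. For $l>A'$, its $l$-th derivative is bounded on every compact set by
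\[
C_l\,b^m\Big(b^{(\beta-l)j}+\sum_{0\le k<j}b^{(l-\beta)(k-j)}|v_k|\Big),
\]
which is $O(1)$ by \eqref{eq:past} and $j/M\to\infty$. Hence along a subsequence $\nabla g_{<j}$ converges in $C^\infty$.

By Proposition~\ref{prop:rig}(b),(c), every limit of $\nabla g$ takes finitely many values on $\hat L$. Being continuous, it agrees on $\hat L$ with a $C^\infty$ function. Thus all the sequences $\ii\hat y^{n+1}\hat p^S$ are null.

Finally, suppose that $\hat y^{n+1}=0$. Then the limits of all $\nabla g$ are $C^\infty$. The lower bound in \eqref{eq:far} cannot come from the phases, so one of these limits has a non-zero derivative of positive order at $0$. This is impossible, since it takes finitely many values on the perfect set $\hat L\ni0$.
\end{proof}

If $\St=\{0\}$, for instance if $b$ is rational, the case $n=1$ is already a contradiction. In general we combine null sequences to produce a series with a long gap.

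\begin{prop}\label{prop:alg}
If $b$ is algebraic, then $s\le s_0$.
\end{prop}
\begin{proof}
In this proof, $c$ and $C$ depend only on $b,\alpha,\kappa$. Fix a large $n$ and apply Lemma~\ref{lem:null} with $4nD$ sequences. Select among them a basis of their span, remove it, and repeat until $4n$ disjoint families have been selected. Their spans are non-zero and decreasing, so all contain a common non-zero $y\in\St$. By multilinearity, $(\ii y)^l$ is null for $l\le4n$. Hence $P(y^2)$ is null for every real polynomial $P$ of degree at most $2n$.

There is $\rho<1$, depending only on $b$, such that $|y_k|\le C\rho^{2(k-k')}\max_{0\le i<D}|y_{k'+i}|$ for $k\ge k'$. Given a large $j_0$, let $j$ maximize $\rho^{-k}|y_k|$ over $k\ge j_0$. Then $j\le j_0+C$, and
\[
|y_k|\le\rho^{k-j}|y_j|\quad(k\ge j),\qquad|y_k|\le B^{j-k}|y_j|\quad(0\le k\le j).
\]
The sequence
\[
p_k=\prod_{i=1}^n\frac{y_k^2\,(y_k^2-y_{j+i}^2)}{y_j^2\,(y_j^2-y_{j+i}^2)}
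\]
is null. It satisfies $p_j=1$, $|p_k|\le C^{n(j-k)}$ for $k<j$, and $|p_k|\le C^n\rho^{2n^2}$ for $k>j$. Since $B^j|y_j|$ is bounded below as $j\to\infty$, the function $F[p]$ agrees on $L$ with a linear combination $\psi$ of $2n+1$ fixed $C^\infty$ functions, with coefficients $O(B^{4nj})$. Put
\[
R(h)=\re\sum_{k=0}^jb^{-\alpha(k-j)}p_kc_ke(b^{k-j}h)-b^{\alpha j}\psi(b^{-j}h),\qquad|h|\le b^j.
\]
Then $|R|\le C^n\rho^{2n^2}$ on $b^jL$. Let $l_0=C_1n$, where $C_1$ is a large integer depending only on $b,\alpha,\kappa$. For $l\in\{l_0,l_0+1\}$ and all sufficiently large $j_0$,
\[
\big|(2\pi)^{-l}R^{(l)}(h)-\re(\ii^lc_je(h))\big|\le\kappa/10.
\]
So on every interval of length $1/100$ we have $|R^{(l)}|\ge\kappa/4$ for one of these two values of $l$. If this interval contains $l+1$ points of $b^jL$ which are $r$-separated, then the divided difference of $R$ at these points gives
\[
\frac\kappa{4\,l!}\le\frac{2^l}{l!\,r^l}\,C^n\rho^{2n^2}.
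\]
For large $n$, this forces $r\le b^{-2cn}$. Consequently, for all large $j_0$, the part of $L$ in any interval of length $b^{-j_0}$ is covered by $Cn$ intervals of length $b^{-j_0-\lfloor cn\rfloor}$. Iterating, we get
\[
s\le\overline{\dim}_BL\le\frac{\log(Cn)}{\lfloor cn\rfloor}.
\]
For large $n$ this contradicts $s>s_0\ge0$.
\end{proof}

\section{Transcendental bases}\label{sec:tr}

Now let $b$ be transcendental. The following lemma will show that the phases $\omega_k$ carry a large amount of entropy, even on a set of small dimension.

\begin{lem}\label{lem:dioph}
There are $c_0>0$ and infinitely many positive integers $T$ for which no real $t$ satisfies
\[
1/2\le|t|\le b^{c_0T^2}\qquad\text{and}\qquad\dist(b^kt,\Z)\le b^{-T}\quad\text{for }0\le k\le T.
\]
\end{lem}
\begin{proof}
The constants here depend only on $b$. For a non-zero $P\in\Z[X]$, let $\mathsf M(P)\ge1$ be its Mahler measure and put $\sz P=\deg P+\log\mathsf M(P)$. This size is additive under products. The sum $\|P\|$ of the moduli of the coefficients satisfies $\|P\|\le2^{\deg P}\mathsf M(P)\le b^{C\sz P}$.

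Let $c_0$ be small, and suppose that such a $t$ exists for every large $T$. Let $\ell\le5c_0T$ be the least positive integer with $|t|\le b^{\ell T/4}$. Define a linear functional $\lambda$ on polynomials of degree at most $T$, letting $\lambda(X^k)$ be the integer nearest to $b^kt$. By Siegel's lemma, for $1\le l\le T$ its kernel contains a non-zero integer polynomial of degree at most $l$, with coefficients bounded by $(2(l+1)b^l|t|)^{1/l}\le4b|t|^{1/l}$. Let $P_1$ and $P_2$ be such polynomials for $l=\ell$ and $l=\lfloor T/2\rfloor$. Their coefficients are bounded by $4b^{1+T/4}$ and $4b^{1+\ell}$, respectively. Therefore
\[
|\lambda(X^{k+1}P_i)-b\lambda(X^kP_i)|\le(1+b)b^{-T}\|P_i\|<1.
\]
By induction, $\lambda$ annihilates all multiples of $P_1$ and of $P_2$ of degree at most $T$. By B\'ezout's identity it annihilates their primitive greatest common divisor $P$. So $|tP(b)|\le b^{-T}\|P\|$.

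Write $P_2=a\prod(X-z)$. Jensen's formula on the circle of radius $2$ gives $|a|\prod\max(1,|z|/2)\le8b^{1+\ell}$. Since $P$ divides $P_2$ in $\Z[X]$ and $\deg P\le\ell$, we get $\mathsf M(P)\le2^\ell\cdot8b^{1+\ell}$, and so $\sz P\le C\ell$. As $|t|\ge b^{(\ell-1)T/4}/2$, it follows that $\log|P(b)|\le-\ell T/5$ for large $T$. By additivity, $P$ has an irreducible factor $Q_T$ whose size $s_T$ satisfies
\[
1\le s_T\le C_1c_0T,\qquad\log|Q_T(b)|\le-s_TT/C_1.
\]
If $Q_T\ne\pm Q_{T+1}$, their resultant is a non-zero integer. In the Sylvester determinant, add to the last column the other columns multiplied by the corresponding powers of $b$. Its entries become of the form $b^iQ_T(b)$ or $b^iQ_{T+1}(b)$. Expanding along this column, we obtain
\[
0\le C_2\,s_Ts_{T+1}-\min(s_T,s_{T+1})\,T/C_1,
\]
which is false if $c_0$ is small. So $Q_T$ is eventually constant up to sign. Then it vanishes at $b$, a contradiction.
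\end{proof}

\begin{prop}\label{prop:tr}
If $b$ is transcendental, then $s\le s_0$.
\end{prop}
\begin{proof}
Take a critical pair $(F,L)$ and triples $(M,N,\sigma)$ with $M=2T$, where $T$ is as in Lemma~\ref{lem:dioph}. Put $\ell=\lfloor c_0T^2\rfloor$ and $\mathcal Q_j=\bigvee_{k=j}^{j+T}\omega_k^{(T)}$. By the lemma, applied to $t=b^j(x'-x)$, every atom of $\mathcal Q_j\vee\DD_{j-\ell}$ has diameter at most $b^{-j}/2$. Hence $H(\mathcal Q_j)\ge H(\DD_j\mid\DD_{j-\ell})-\log2$ for $j\ge\ell$. Since $\ell=o(N)$, \eqref{eq:avg} gives
\begin{equation}\label{eq:square}
\E\,H(\mathcal Q_j)\ge cM^2.
\end{equation}

\emph{Step 1. The coupling.} We use a large integer $K$, a small $\delta>0$, and an integer $A\ge1/\delta$. For $a\in\Z$ put $R(a)=M-\alpha a/2$. A \emph{site} is a pair of integers $(a,m)$ with $a\ge0$ and $1\le m\le R(a)$. Order the sites linearly so that $m-Aa$ is non-decreasing. Let
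\[
J_k(x)=\big(b^{(\alpha-l)k}F_{<k}^{(l)}(x)\big)_{1\le l\le A}.
\]
These vectors are bounded by a constant depending on $A$.

Fix $j_0\ge1$. Let $\HH_0$ be the common refinement of $\omega_{j_0+a}^{(K)}$ and $\mathcal P_{j_0+a}$ for all $0\le a\le2M/\alpha$, and of $J_{j_0+a}^{(M)}$ for those $a$ in this range which are divisible by $\lfloor\delta M/(2A)\rfloor$. There are boundedly many such $a$, so $H(\HH_0)=o(M^2)$. For a site $(a,m)$, let $\HH(a,m)$ be the common refinement of $\HH_0$ and all $\omega_{j_0+a'}^{(m'+K)}$, where $(a',m')$ is an earlier site with $m'\equiv m\pmod K$. Then for $a'\ge0$,
\begin{equation}\label{eq:refine}
\HH(a,m)\text{ refines }\omega_{j_0+a'}^{(n)}\quad\text{whenever }0\le n\le\min\big(R(a'),\,m+A(a'-a)\big).
\end{equation}
All pairs with $0\le a\le T$ and $1\le m\le T$ are sites. Applying the chain rule in each residue class modulo $K$, we get
\[
\sum_{(a,m)}H\big(\omega_{j_0+a}^{(m+K)}\mid\HH(a,m)\big)\ge K\big(H(\mathcal Q_{j_0})-o(M^2)\big).
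\]

Now let $j,m$ be random as usual. Choose an integer $a\in[0,2M/\alpha]$ uniformly and independently, and put $j_0=j-a$. If $j_0\ge1$ and $(a,m)$ is a site, choose $x,x'$ as in Lemma~\ref{lem:fano}, with $\HH=\HH(a,m)$. Otherwise let $x=x'$ have law $\sigma$. This is a coupling. By \eqref{eq:square}, the mean of $H(\omega_j^{(m+K)}\mid\HH)$, counted as $0$ in the second case, is eventually at least $c_1K$, where $c_1>0$ does not depend on $K,\delta,A$. By Lemma~\ref{lem:fano}, we can fix $K$ so that $|\omega_j(x)-\omega_j(x')|\ge b^{-m-K}/2$ with probability at least $c_1/2$. Then we can fix $\delta$ so that with probability at least $p=c_1/4$ we also have
\[
a\ge\delta M,\qquad m\le R(a)-\delta M.
\]
\emph{The numbers $K,\delta,p$ do not depend on $A$.} Apply Proposition~\ref{prop:rig} to this event, and let $\hat c_k$ be the coefficients of $\hat F$.

\smallskip
\emph{Step 2. The limit.} By \eqref{eq:refine}, for all $k\in\Z$,
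\begin{equation}\label{eq:profile}
b^m|v_{j+k}|\le b\,\big(b^{-Ak}+b^{-\delta M+\alpha k/2}\big).
\end{equation}
Indeed, the bound is trivial if $m+Ak\le0$ or $R(a+k)\le0$, and this includes all $k<-a$. It follows that $\nabla(F-F_{<j})$ converges uniformly along a subsequence, and that the derivatives of $\nabla F_{<j}$ of order greater than $A$ are bounded.

Choose $0\le k_1\le\delta M/(2A)$ so that $\HH_0$ refines $J_{j+k_1}^{(M)}$. For $1\le l\le A$, the $l$-th derivative of $\nabla F_{<j+k_1}$ at $0$ is $O(b^{m-M+Ak_1})=o(1)$. By \eqref{eq:profile}, the terms with indices in $[j,j+k_1)$ contribute $O(1)$ to this derivative. So the $l$-th derivative of $\nabla F_{<j}$ at $0$ is bounded. Its value at $0$ is bounded as well, since $\nabla F(0)=0$.

Hence along a subsequence $\nabla F\to G$ uniformly on $[-1,1]$, and $b^mv_{j+k}\to\hat v_k$, where $|\hat v_k|\le b^{1-Ak}$ and $|\hat v_0|\ge b^{-K}/2$. The function $G$ is of class $C^A$. By Proposition~\ref{prop:rig}(b), the derivatives $G',\dots,G^{(A)}$ vanish on $\hat L$, and in particular at $0$. Passing to the limit term by term, we find
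\[
g_A(h):=(2\pi)^{-A-1}\re G^{(A)}(h)=\re\sum_{k\in\Z}b^{-\alpha k}z_k\big(e(b^kh)-1\big),\qquad z_k=\ii^{A+1}b^{Ak}\hat v_k\hat c_k.
\]
Here $|z_k|\le b$ and $|z_0|\ge\kappa b^{-K}/2$. Integration by parts shows that on the convex hull of $\hat L$, the function $g_A$ is orthogonal to all polynomials of degree at most $A-2$.

\smallskip
\emph{Step 3. Conclusion.} Let $A\to\infty$. The bounds on $z_k$ do not depend on $A$. By Proposition~\ref{prop:rig}(a), neither does the lower bound on $\diam\hat L$. Along a subsequence, the coefficients $z_k$ converge, and the convex hulls converge to a non-degenerate interval. On this interval the limit of $g_A$ is orthogonal to all polynomials, so it vanishes. Its coefficient $z_0$ is non-zero, which contradicts Lemma~\ref{lem:uniq}.
\end{proof}

Propositions~\ref{prop:alg} and~\ref{prop:tr} give $s\le s_0$, first for $d=1$ and then for $d=2$. By Lemma~\ref{lem:red}, this proves Theorem~\ref{thm:cover}, and hence Theorem~\ref{thm:main}.

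\end{document}
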